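\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.82]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bD}{\bar\Delta}
\newcommand{\tE}{\widetilde E}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{result}{Main result}
\numberwithin{equation}{section}

\begin{document}
\title{Kramers' turnover and long jumps in Fokker--Planck equations\\ with tilted periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
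\maketitle

\begin{abstract}
We determine the low-temperature dynamics of the kinetic Fokker--Planck equation with a tilted periodic potential, uniformly in the friction $0<\gamma\le\gamma_0$. For small tilts below the threshold for running solutions, the masses in the wells follow an explicit lattice equation with jumps of every length. We also obtain the effective velocity and the effective diffusion with their exact prefactors. This proves the turnover formulas which Mel'nikov and others derived formally in order to connect Kramers' laws for weak and for moderate friction. The appendix proves the Mel'nikov--Meshkov formula for an asymmetric double-well potential.
\end{abstract}

\noindent Keywords: \emph{Kramers' turnover problem, kinetic Fokker--Planck equation, tilted periodic potential, singular limits, Wiener--Hopf factorization}

\smallskip\noindent MSC (2020): 35B25, 35Q84, 60J60, 82C31

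\tableofcontents

\section{Introduction}

The subject of this paper is the kinetic Fokker--Planck equation
\begin{equation}\label{PDE}
\partial_t\varrho+p\,\partial_q\varrho-W'(q)\,\partial_p\varrho=\gamma\,\partial_p(p\varrho+\eps\,\partial_p\varrho),\qquad W(q)=H(q)-\sigma q .
\end{equation}
Here $H$ is a periodic potential, $\sigma\ge0$ is the tilt, $\gamma>0$ is the friction, and $\eps>0$ is a small temperature. The solution is the probability density of the Langevin process $X_t=(q_t,p_t)\in\R^2$ given by
\begin{equation}\label{SDE}
\mathrm dq=p\dd t,\qquad \mathrm dp=-W'(q)\dd t-\gamma p\dd t+\sqrt{2\gamma\eps}\dd B .
\end{equation}
Herrmann and Niethammer \cite{HN18} studied the overdamped version of \eqref{PDE}. They proved that the masses in the wells of $W$ obey a nearest-neighbor lattice equation in the limit $\eps\to0$.

With inertia, the answer depends on the ratio $\gamma/\eps$. Kramers \cite{Kra40} found two different escape rates. For moderate friction, escape is limited by the passage over the barrier. For very weak friction it is limited by the slow diffusion of the energy, and the rate is proportional to $\gamma$. Finding one formula that covers both cases became known as \emph{Kramers' turnover problem}; see the review \cite{HTB90}. Mel'nikov and Meshkov \cite{MM86} gave a formal solution by replacing the dynamics near the barrier energy with a Gaussian random walk, and \cite{PGH89} is a different formal approach. The first method was extended to periodic and tilted potentials, where it predicts jumps over many wells \cite{Mel91,FST93,GP94}.

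The rigorous results known to us concern the two ends of the friction range. For fixed $\gamma$ and $\eps\to0$, sharp asymptotics of eigenvalues and transition times are proved in \cite{HHS11,BLM22,LRS25}. For fixed $\eps$ and $\gamma\to0$, averaging leads to a diffusion on a graph \cite{FW98} and determines the effective diffusion \cite{HP08}. Transport in tilted potentials is analyzed in \cite{LPK13,CY15}. We are not aware of a proof of the turnover formulas. Our contribution is such a proof, with no relation imposed between $\gamma$ and $\eps$. The form of the answer is due to the physics literature cited above.

\subsection{Effective mass transport across the turnover}

\begin{assumption}[periodic potential]
The function $H$ is smooth and $L$-periodic. It has exactly two critical points per period, and both are nondegenerate.
\end{assumption}

For small $\sigma$ the potential $W$ has minima $P_j=P_0+jL$ and maxima $Q_j=Q_0+jL$, with $Q_{j-1}<P_j<Q_j$. We call $\{Q_{j-1}<q\le Q_j\}$ the $j$-th \emph{cell}, and denote by $m_j(t)$ the mass of $\varrho(t)$ in this cell. With
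\[
\omega_P^2=W''(P_0),\qquad \omega_Q^2=-W''(Q_0),\qquad \lambda=\sqrt{\omega_Q^2+\gamma^2/4}-\gamma/2,
\]
the transition state rate and Kramers' rate for moderate friction are
\begin{equation}\label{Gamma}
\Gamma_0=\frac{\omega_P}{2\pi}\exp\Big(-\frac{W(Q_0)-W(P_0)}{\eps}\Big),\qquad \Gamma=\frac{\lambda}{\omega_Q}\,\Gamma_0 .
\end{equation}
Let $p_0=\sqrt{2(\max H-H)}$ and $S=\int_0^Lp_0\dd q$. A weakly damped particle at the barrier energy loses the energy $\gamma S$ per cell by friction, while the barriers drop by $\sigma L$ per cell. The relevant parameters are therefore
\[
\Delta=\frac{\gamma S}{\eps},\qquad F=\frac{\sigma L}{\eps},\qquad \bD=\min\{1,\Delta\}.
\]

\begin{assumption}[range of parameters]\label{A:par}
We fix arbitrary $\gamma_0>0$ and $\eta\in(0,1)$, and suppose that
\[
0<\gamma\le\gamma_0,\qquad 0\le F\le(1-\eta)\Delta,\qquad \sigma\le\sigma_0,
\]
where $\sigma_0>0$ is a small constant depending only on $H$, $\gamma_0$ and $\eta$.
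\end{assumption}

For weak friction the last condition follows from the second one, and $F=\Delta$ is the threshold at which running solutions appear \cite[Chapter 11]{Ris89}. We do not treat the running regime.

To state the limit model we set
\begin{equation}\label{alpha}
\alpha(\Delta,F)=\frac12\erfc\Big(\frac{\Delta-F}{2\sqrt\Delta}\Big)+\frac{e^F}2\erfc\Big(\frac{\Delta+F}{2\sqrt\Delta}\Big),
\end{equation}
\begin{equation}\label{M}
M(z)=\exp\sum_{n\ge1}\frac{(z^n+e^{-nF}z^{-n})\,\alpha(n\Delta,nF)-\alpha(2n\Delta,0)}{n},
\end{equation}
and define rates $r_n$ by the Fourier expansion
\begin{equation}\label{Omega}
\Omega(z):=\Gamma\,(z-1)(1-e^{-F}z^{-1})\,M(z)=\sum_{n\ne0}r_n(z^n-1),\qquad |z|=1 .
\end{equation}
The $r_n$ turn out to be nonnegative. Let $\breve m$ solve
\begin{equation}\label{lattice}
\frac{\mathrm d}{\mathrm dt}\breve m_j=\sum_{n\ne0}r_n(\breve m_{j-n}-\breve m_j),\qquad \breve m_j(0)=\ind_{\{j=0\}} .
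\end{equation}
For fixed parameters, the process \eqref{SDE} is geometrically ergodic modulo $L$. Hence $q_t/t$ converges to an effective velocity $V$, and $q_t-Vt$ satisfies a functional central limit theorem with variance $2Dt$; see \cite{LPK13} and the references there. Neither $V$ nor $D$ depends on the initial data.

\begin{result}
As $\eps\to0$, the following holds uniformly in all $\gamma$ and $\sigma$ that satisfy Assumption \ref{A:par}.
\begin{enumerate}
\item Suppose that the probability density $\varrho(0)$ is bounded by $e^{1/\eps}$ and supported in a sufficiently small fixed ball around $(P_0,0)$. Then, for every $t_*>0$ and every bounded Lipschitz function $\varphi$,
\begin{equation}\label{main1}
\sup_{0\le t\le t_*/(\Gamma\bD)}\Big|\sum_j\varphi(\bD j)\big(m_j(t)-\breve m_j(t)\big)\Big|\to0 .
\end{equation}
If $\Delta$ stays bounded away from zero, then $\sum_j|m_j-\breve m_j|\to0$ uniformly on the same time interval.
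\item The effective velocity and diffusion satisfy
\begin{align}
V&=(1+o(1))\,L\,\Gamma M(1)\,(1-e^{-F}),\label{mainV}\\
D&=(1+o(1))\,L^2\,\Gamma M(1)\Big(\frac{1+e^{-F}}2+(1-e^{-F})\sum_{n\ge1}(1-e^{-nF})\,\alpha(n\Delta,nF)\Big).\label{mainD}
\end{align}
\end{enumerate}
\end{result}

The result contains three regimes. If $\gamma\gg\eps$, then $M\to1$, and \eqref{lattice} becomes the nearest-neighbor equation of \cite{HN18} with rates $\Gamma$ and $e^{-F}\Gamma$. If $\gamma$ is of order $\eps$, jumps over several wells occur on the same time scale. If $\gamma\ll\eps$, the jumps have length of order $1/\Delta$, they occur on the time scale $1/(\Gamma\Delta)$ of Kramers' weak-friction law, and $M(1)\sim2\Delta/(\Delta^2-F^2)$. In the second statement the limit $t\to\infty$ is taken before $\eps\to0$.

\subsection{Flux formula and proof strategy}

The proof has three steps.
\begin{enumerate}
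\item \emph{Substitute masses and an exact flux formula.} As in \cite{HN18}, we replace the indicator function of a cell by a weight adapted to the dynamics. Our weight is the probability of being captured in the given well. In \S\ref{s:flux} we express all jump rates through one integral over a barrier, in the spirit of the reactive flux method \cite{Cha78}. The required a priori bounds come from the Lyapunov function in \S\ref{s:prelim}.
\item \emph{Boundary layer at the barrier energy.} In \S\ref{s:layer} we test the equation for the weights with functions of the energy and pass to weak limits. For $\gamma=O(\eps)$ this yields the boundary value problems of \cite{MM86,Mel91} without following trajectories through the saddle. Related layers occur for cellular flows \cite{Kor04}.
\item \emph{Loss of memory inside a well.} In \S\ref{s:limit} we show that successive jumps are almost independent. We use an $L^k$ estimate because, unlike the usual smoothing estimates, it is uniform as $\gamma\to0$.
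\end{enumerate}
Appendix \ref{s:dw} applies the same method to a double-well potential.

\section{Asymptotic analysis}

Throughout, $\eps$ is small. The constants $c,C>0$ and all $o(1)$ terms are uniform under Assumption \ref{A:par}.

\subsection{Preliminaries}\label{s:prelim}

We write
\[
E=\tfrac12p^2+W(q),\qquad R^2=p^2+W'(q)^2,\qquad \cL=p\,\partial_q-W'\partial_p+\gamma(\eps\,\partial_p^2-p\,\partial_p),
\]
and $\cL_0$ for the first-order part of the generator $\cL$. The infinite measure $\mu=e^{-E/\eps}\dd q\dd p$ is invariant. In $L^2(\mu)$, the Hamiltonian part of $\cL$ is antisymmetric and the remaining part is symmetric.

We first construct a periodic substitute for $E$. The cross term $pW'$ in its definition is the usual one from hypocoercivity.

\begin{lemma}[modified energy]\label{L:energy}
There is a smooth function $\tE$, periodic in $q$, such that $\tE(Q_j,p)=p^2/2$ and
\[
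-C\gamma R^2\le\cL_0\tE\le-c\gamma R^2,\qquad |\partial_p\tE|\le CR,\qquad |\partial_p^2\tE|\le C .
\]
On cell $0$, the function $\tE-\min\tE$ is comparable to $p^2+(q-P_0)^2$, and $\tE=E-W(Q_0)+O(\gamma)$ in $C^1$ on bounded sets.
\end{lemma}

\begin{proof}
Choose a smooth $\beta_0$ which is constant near each maximum of $H$ and satisfies
\[
\beta_0(q+L)=\beta_0(q)+L,\qquad 0\le\beta_0'\le(1+\eta/4)\,Lp_0/S .
\]
If $\delta_1$ and $\sigma_0$ are small, then $p_0\le(1+\eta/4)|p|$ at all points of cell $j$ with $\beta_0'\neq0$ and $E\ge W(Q_j)-2\delta_1$. Since $\sigma L\le(1-\eta)\gamma S$, we have $\sigma|p|\beta_0'\le(1-\eta/2)\gamma p^2$ at these points.

Let $\chi$ increase smoothly from $0$ to $1$ on $[-2\delta_1,-\delta_1]$. On cell $j$ put
\[
\beta=\beta_0(P_j)+\chi\big(E-W(Q_j)\big)\big(\beta_0(q)-\beta_0(P_j)\big).
\]
Near the boundaries of the cells $\beta=\beta_0$, so $\beta$ is smooth. Moreover $|\partial_p\beta|\le C|p|$ and $|\partial_p^2\beta|\le C$. The function
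\[
\tE=E+\sigma\beta+a\gamma pW'-W(Q_0)-\sigma\beta_0(Q_0)
\]
is periodic, and
\[
\cL_0\tE=-\gamma p^2+\sigma\chi p\beta_0'-\sigma\gamma p\,\partial_p\beta+a\gamma\big(p^2W''-W'^2-\gamma pW'\big).
\]
All claims follow when $a>0$ and $\sigma_0$ are small, because $\sigma\le C\gamma$ and $\beta$ is constant near $(P_j,0)$.
\end{proof}

Fix a narrow strip $\Sigma=\{|q-P_0|<\delta_P\}$ on which $W''\ge c$. Choose $\delta_A>0$ such that $\tE\ge\min\tE+2\delta_A$ on the rest of cell $0$. Let $A_j$ be the part of $\{\tE\le\min\tE+\delta_A\}$ in cell $j$, and let $A=\bigcup_jA_j$. The ball in the main result is any ball of fixed radius contained in $A_0$.

Near the saddle $(Q_0,0)$, the stable manifold of the deterministic flow is a graph $p=p_{\rm s}(q)$ over an interval $|q-Q_0|\le\delta_Q$. It depends smoothly on $(\gamma,\sigma)\in[0,\gamma_0]\times[0,\sigma_0]$ and satisfies $p_{\rm s}p_{\rm s}'=-W'-\gamma p_{\rm s}$. Therefore $\zeta=p-p_{\rm s}(q)$ obeys the exact equation
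\begin{equation}\label{zeta}
\mathrm d\zeta=\Lambda(q)\,\zeta\dd t+\sqrt{2\gamma\eps}\dd B,\qquad \Lambda=-\gamma-p_{\rm s}'=\lambda+O(|q-Q_0|).
\end{equation}
We take $\delta_Q$ so small that $\Lambda\ge\lambda_*>0$ and $|\zeta|\le CR$ for $|q-Q_0|\le\delta_Q$, and that this strip does not meet $A$.

\begin{lemma}[Lyapunov function]\label{L:lyap}
There are a constant $\theta\in(0,\frac12)$ and a periodic function $G$ with $|G-\tE/\eps|\le C$ such that
\begin{equation}\label{lyap}
(\cL-\gamma\ind_A)\,e^{\theta G}\le-c\gamma\,(1+R^2/\eps)\,e^{\theta G}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\cL(\tE/\eps)\le\gamma(C-cR^2/\eps)$. Outside $A$, a correction is thus needed only within distance $O(\sqrt\eps)$ of the saddles.

\emph{Correction at the saddle.} Let $w^2=2\gamma\eps/\lambda_*$ and let $N$ be a large constant. Let $\chi_1(q)$ be a cutoff supported in $|q-Q_0|<\delta_Q$ and equal to $1$ near $Q_0$. Let $\chi_2(\zeta)$ be an even cutoff, equal to $1$ for $|\zeta|\le N\sqrt\eps$ and to $0$ for $|\zeta|\ge2N\sqrt\eps$, with $|\chi_2'|\le C/(N\sqrt\eps)$. Define the compactly supported function $\ell\ge0$ by $\ell'=-\chi_2\,\zeta/(\zeta^2+w^2)$. Let $Y_1$ be the periodic extension of $\chi_1(q)\ell(\zeta)$.

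With $v=\zeta^2/(\zeta^2+w^2)$ we have
\[
-\Lambda v+\gamma\eps\,\frac{\zeta^2-w^2}{(\zeta^2+w^2)^2}\le-\frac{\lambda_*}2\big(v+(1-v)^2\big)\le-\frac{3\lambda_*}8 .
\]
By \eqref{zeta}, and since $R^2\ge cN^2\eps$ where $\chi_2'\ne0$, it follows that
\begin{equation}\label{Y1}
\cL Y_1\le-\tfrac38\lambda_*\chi_1\chi_2+CN^{-4}R^2/\eps+p\chi_1'\ell ,
\end{equation}
with $C$ independent of $N$. On the support of $\ell$ we have
\begin{equation}\label{ell}
\ell\le\tfrac12\log\frac{4N^2\eps+w^2}{\zeta^2+w^2},
\end{equation}
so $\gamma Y_1$ is bounded. On the support of $\chi_1'\ell$, both $|p|$ and $R$ are comparable to $1$. If $\gamma\ge\eps^2$, the last term in \eqref{Y1} is therefore at most $C_NR^2\log(1/\eps)$, and we put $Y_2=0$.

\emph{Correction for very weak friction.} If $\gamma<\eps^2$, choose $\chi_3$ supported in $[-2,2]$ with
\[
|\chi_3|+|\chi_3'|\le C,\qquad \chi_3''\ge-C,\qquad \chi_3''(y)=(y^2+\gamma/\eps)^{-1/4}\quad\text{for }|y|\le1 .
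\]
Put $Y_2=-(\eps/\gamma)\chi_3(\tE/\eps)$ and $Z=(\tE/\eps)^2+\gamma/\eps$. Lemma \ref{L:energy} gives
\[
\cL Y_2\le C(R^2+\eps)-\ind_{\{Z\le1\}}Z^{-1/4}|\partial_p\tE|^2 .
\]
On the stable manifold $\tE=O(\gamma)$. On the support of $\chi_1'\ell$ we hence have $|\tE|\le C(|\zeta|+\gamma)$, so that $Z\le C(\zeta^2+w^2)/\eps^2$. We also have $|\partial_p\tE|\ge c$ there. By \eqref{ell}, $\ell\le C_N\log(1/\eps)+\log_+(1/Z)$ on this set, and the last logarithm is absorbed by $Z^{-1/4}$ up to a constant. In both cases we have shown that
\[
p\chi_1'\ell+\cL Y_2\le C_NR^2\log(1/\eps)+C\eps=o(1)\,(1+R^2/\eps).
\]

\emph{Conclusion.} Let $G=\tE/\eps+C_0\gamma(Y_1+Y_2)$. Outside $A$ and the periodic copies of $\{\chi_1\chi_2=1\}$ we have $R^2/\eps\ge cN^2$. Choosing first $C_0$ and then $N$ large, we obtain
\[
\cL G\le-c\gamma(1+R^2/\eps)+C\gamma\ind_A .
\]
Since $|\ell'|\le1/w$, we also have $\gamma\eps|\partial_pG|^2\le C\gamma(1+R^2/\eps)$. This gives \eqref{lyap} for small $\theta$.
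\end{proof}

We attach to the process an independent Poisson clock of rate $\gamma$. The \emph{capture time} $T$ is the first ring at which $X\in A$, and $J$ is defined by $X_T\in A_J$. By \eqref{lyap},
\begin{equation}\label{superm}
\ind_{\{t<T\}}\exp\Big(\theta G(X_t)+c\gamma\int_0^t(1+R^2/\eps)\dd t'\Big)\quad\text{is a supermartingale.}
\end{equation}

\begin{corollary}[a priori bounds]\label{C:bounds}
The time $T$ is almost surely finite. For $x$ in the closure of cell $0$ and $n\ge1$,
\begin{equation}\label{tail}
\Prob_x(|J|\ge n)\le C\exp\big(\theta\tE(x)/\eps-c\Delta(n-1)\big).
\end{equation}
For $x\in A_0$ we have
\begin{gather}
\E_x\big[e^{c\Delta|J|};J\ne0\big]+\Prob_x(X\text{ leaves }\Sigma\text{ before }T)\le e^{-c/\eps},\label{rare}\\
\Prob_x(T>t)\le e^{C/\eps-c\gamma t},\qquad \gamma\,\E_x\int_0^T\ind_{A^c}(X_t)\dd t\le C\eps,\qquad \gamma\,\E_xT=1+O(\eps).\label{time}
\end{gather}
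\end{corollary}

\begin{proof}
The finiteness and the tail of $T$ follow from \eqref{superm} and $G\ge-C/\eps$. Along any path,
\begin{equation}\label{action}
\int R^2\dd t\ge2\int|W'(q)|\,|\mathrm dq| .
\end{equation}
If $|J|\ge n$, then before time $T$ the path reaches a line $q=Q_j$ after crossing $n-1$ full cells. Since $G\ge-C$ on these lines, optional stopping gives \eqref{tail}. On $A_0$ we have $\tE\le-c$, and $\Delta\le C/\eps$. After decreasing $c$, this bounds the first term in \eqref{rare}. The second term is bounded by stopping at $\partial\Sigma$.

Dynkin's formula and \eqref{lyap} yield
\[
c\gamma\,\E_x\int_0^T(1+R^2/\eps)\,e^{\theta G}\dd t\le e^{\theta G(x)} .
\]
Outside $A$ the integrand is at least $c\,e^{\theta G(x)}/\eps$. Indeed, $\tE\ge\tE(x)$ there, and either $R\ge c$ or $\tE\ge\tE(x)+\delta_A$. This proves the second bound in \eqref{time}. The third follows because the time spent in $A$ before $T$ has mean $1/\gamma$.
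\end{proof}

\subsection{Substitute masses and their flux}\label{s:flux}

The weight $\Prob_x(J=j)$ is our substitute for the indicator function of cell $j$. We combine these weights into
\[
u(x)=\E_xz^J,\qquad z=e^{s\bD},\qquad |\re s|<c_1,
\]
where $c_1\le\eta^2/8$ is a small constant. By \eqref{tail}, $u$ is analytic in $s$ and $|u|\le C(1+e^{\theta\tE/\eps})$ on cell $0$. Moreover,
\begin{equation}\label{ueq}
\cL u=\gamma\sum_j\ind_{A_j}(u-z^j),\qquad u(q+L,p)=z\,u(q,p).
\end{equation}
The equation holds in the sense of distributions, and $u$ is smooth outside $A$ by hypoellipticity.

Near the barrier energy we use the variable $y=(E-W(Q_0))/\eps$. We write $u_\pm(q,y)$ for the values of $u$ on $\pm p>0$. At pairs $(q,y)$ which do not occur we put $u_\pm=0$ and $|p|=0$. Since $\partial_y|p|=\eps/|p|$, a function $\psi(y)$ with compactly supported derivative satisfies, over any bounded interval in $q$,
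\begin{equation}\label{change}
\int u\,\gamma(\eps\partial_p^2-p\partial_p)\psi\dd\mu=\eps e^{-W(Q_0)/\eps}\,\frac\Delta S\sum_\pm\iint u_\pm\,\partial_y\big(|p|e^{-y}\psi'\big)\dd y\dd q .
\end{equation}
Let $\pi=\mu(\,\cdot\mid A_0)$. By Laplace's method,
\[
\Gamma_\eps:=\eps e^{-W(Q_0)/\eps}/\mu(A_0)=(1+o(1))\,\Gamma_0 .
\]
The normalized flux of $u$ across the barrier is
\[
\Phi_\eps(z)=\frac1\eps\int_\R p\,u(Q_0,p)\,e^{-p^2/2\eps}\dd p=\int_0^\infty(u_+-u_-)(Q_0,y)\,e^{-y}\dd y .
\]
It is analytic and uniformly bounded for $|\re s|<c_1$, and $\Phi_\eps(1)=0$.

\begin{proposition}[flux formula]\label{P:flux}
We have
\begin{equation}\label{flux}
\gamma\,\E_\pi(z^J-1)=\Gamma_\eps\,(1-e^{-F}z^{-1})\,\Phi_\eps(z)
\end{equation}
and $\gamma\,\Prob_\pi(J\ne0)\le C\Gamma_0\bD$.
\end{proposition}

\begin{proof}
Integrate \eqref{ueq} against $\mu$ over cell $0$. There is no contribution from $|p|=\infty$, because $\theta<1/2$. The left side gives $\int p\,u\,e^{-E/\eps}\dd p$ at $q=Q_0$ minus the same integral at $q=Q_{-1}$. The second integral is $e^{-F}z^{-1}$ times the first. This proves \eqref{flux}.

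Averaging \eqref{flux} over $|z|=1$ gives $\gamma\Prob_\pi(J\ne0)\le C\Gamma_0$. Next, test \eqref{ueq} on cell $0$ with a function $\psi(y)$ that equals $1$ for $y\le-2$ and $0$ for $y\ge-1$. By \eqref{change},
\begin{equation}\label{flux2}
\gamma\,\E_\pi(z^J-1)=\Gamma_\eps\frac\Delta S\sum_\pm\iint u_\pm\,\partial_y\big(|p|e^{-y}\psi'\big)\dd y\dd q .
\end{equation}
For $|z|=1$ we have $|u|\le1$, so the right side is $O(\Gamma_0\Delta)$. Averaging again completes the proof.
\end{proof}

\subsection{Asymptotics of the flux}\label{s:layer}

We begin with the function $M$. Put $f=F/\Delta\in[0,1-\eta]$ and
\begin{equation}\label{symbol}
g_\pm(\xi)=z^{\pm1}\exp\big(\Delta\xi(\xi-1)\pm F\xi\big),\qquad \cK=\frac{1-g_+g_-}{(1-g_+)(1-g_-)} .
\end{equation}
On the line $\re\xi=\eta/2$ we have $|g_\pm|\le e^{-\Delta\eta^2/8}$. If $|z|=1$, then $|g_\pm|<1$ on the whole strip $0<\re\xi<\eta$. In these regions
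\[
\log\cK=\sum_{n\ge1}\frac{g_+^n+g_-^n-(g_+g_-)^n}{n}=\int_\R e^{\xi x}\,\mathfrak n(\mathrm dx),
\]
where $\mathfrak n$ is a series of multiples of Gaussian measures, and the integral converges absolutely.

The number \eqref{alpha} is the mean of $\min\{1,e^x\}$ under the normal law with mean $F-\Delta$ and variance $2\Delta$. It satisfies $\alpha(\Delta,-F)=e^{-F}\alpha(\Delta,F)$. Hence
\begin{equation}\label{logM}
\log M(z)=\int_\R\min\{1,e^x\}\,\mathfrak n(\mathrm dx)=\frac1{2\pi i}\int_{\re\xi=\eta/2}\frac{\log\cK(\xi)}{\xi(1-\xi)}\dd\xi .
\end{equation}

\begin{lemma}[limits of $M$]\label{L:M}
The following limits hold locally uniformly in $|\re s|<c_1$. If $\Delta\to\infty$, then $M\to1$. If $\Delta\to0$ and $f$ converges, then
\begin{equation}\label{Msmall}
\Delta\,M(e^{s\Delta})\to\frac{2}{(1-\xi_+)(1-\xi_-)\,\xi_+'\xi_-'} ,
\end{equation}
where $\xi_\pm,\xi_\pm'$ are the roots of $\xi^2-(1\mp f)\xi\pm s$ with $\re\xi_\pm<\eta/2<\re\xi_\pm'$. In particular, $c\le\bD M(1)\le C$ for all parameters.
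\end{lemma}

\begin{proof}
The first limit is immediate from \eqref{logM}. For $\Delta\to0$ we have, on the line of integration,
\[
(1-g_\pm)/\Delta\to(\xi-\xi_\pm)(\xi'_\pm-\xi),\qquad (1-g_+g_-)/\Delta\to2\xi(1-\xi).
\]
The left sides have real part at least $c$ and modulus at most $C(1+|\xi|^2)$, so dominated convergence applies to their logarithms. By the residue theorem, the contour integral in \eqref{logM} evaluates $\log(\xi-\xi_\pm)$ and $\log\xi$ at $\xi=1$, evaluates $\log(\xi_\pm'-\xi)$ and $\log(1-\xi)$ at $\xi=0$, and reproduces constants. This gives \eqref{Msmall}. The last claim follows from the two limits and continuity.
\end{proof}

\begin{theorem}[turnover formula for the flux]\label{T:flux}
Locally uniformly in $|\re s|<c_1$, and hence together with all $s$-derivatives,
\[
\Phi_\eps(z)-\frac\lambda{\omega_Q}\,(z-1)M(z)\to0,\qquad z=e^{s\bD}.
\]
\end{theorem}

\begin{proof}
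It suffices to consider sequences $\eps\to0$ along which $\gamma$, $\sigma$, $f$ and $\Delta\in[0,\infty]$ converge. We keep these letters for the limits and pass to subsequences freely. Both terms are analytic and locally uniformly bounded. By Vitali's theorem we may therefore fix an imaginary $s$. Then $|z|=1$ and $|u|\le1$.

\medskip
\emph{Step 1: the case $\Delta\to\infty$.} Start at $(Q_0,\sqrt\eps x)$ with $x$ fixed. Let $\tau$ be the exit time from $|q-Q_0|<\delta$, where $\delta\le\delta_Q$. By \eqref{superm} and \eqref{action}, the probability of meeting any line $q=Q_j$ between the times $\tau$ and $T$ is at most $C_xe^{-c\delta^2\Delta}\to0$. With probability tending to one, we thus have $J=1$ after an exit to the right and $J=0$ after an exit to the left.

At an exit to the right $p\ge0>p_{\rm s}$, and at an exit to the left $p\le0<p_{\rm s}$. So the side is given by the sign of $\zeta_\tau$. By \eqref{zeta}, this is the sign of
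\[
\frac{x}{\sqrt{2\gamma}}+\int_0^\tau\exp\Big(-\int_0^t\Lambda\dd t'\Big)\dd B_t .
\]
Gronwall's inequality shows that $\tau\to\infty$ in probability. The stochastic integral therefore differs from $\int_0^\infty e^{-\lambda t}\dd B_t$ by $O(\delta)+o(1)$ in $L^2$. Let $\mathcal N$ be the standard normal distribution function. Since $\delta$ is arbitrary,
\[
u(Q_0,\sqrt\eps x)=1+(z-1)\,\mathcal N\big(x\sqrt{\lambda/\gamma}\big)+o(1).
\]
The claim follows from dominated convergence and
\[
\int_\R x\,\mathcal N\big(x\sqrt{\lambda/\gamma}\big)e^{-x^2/2}\dd x=\sqrt{\frac{\lambda}{\lambda+\gamma}}=\frac\lambda{\omega_Q}.
\]

\medskip
\emph{Step 2: weak limits for bounded $\Delta$.} Now $\gamma,\sigma\to0$ and $\lambda/\omega_Q\to1$. We shift $q$ by $O(\sigma)$ so that the $Q_j$ do not depend on $\eps$. For $\psi\in C_c^\infty(\R)$ and an interval $[q_1,q_2]$ put
\begin{equation}\label{I}
I_\pm=\pm\Big[\int u_\pm\psi\,e^{-y}\dd y\Big]_{q_1}^{q_2}+\frac\Delta S\int_{q_1}^{q_2}\!\!\int u_\pm\,\partial_y\big(|p|e^{-y}\psi'\big)\dd y\dd q .
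\end{equation}
On the support of $\psi(y)$ we have $\cL u=0$. Testing this equation and using \eqref{change} gives
\begin{equation}\label{weak}
I_++I_-=0,\qquad\text{and}\qquad I_+=I_-=0\ \text{ if }|p|>0\text{ on }[q_1,q_2]\times\operatorname{supp}\psi .
\end{equation}
On bounded sets $|p|\to p_0(q)$ uniformly, and $\int_{\operatorname{supp}\psi}\partial_y|p|\dd y=O(\sqrt\eps)$. So the inner integral in the last term of \eqref{I} equals $p_0(q)\int u_\pm(e^{-y}\psi')'\dd y+o(1)$.

By \eqref{weak}, the maps $q\mapsto\int u_\pm\psi e^{-y}\dd y$ have Lipschitz constant $O(\Delta)$ on compact subintervals of the open cells. If $\operatorname{supp}\psi\subset(0,\infty)$, this also holds across $Q_0$. By the Arzel\`a--Ascoli theorem, $u_\pm(q,\cdot)\to U_\pm(q,\cdot)$ weakly-$*$ in $L^\infty$ for every $q\notin\{Q_j\}$, and $U_\pm$ has one-sided weak-$*$ limits at the barriers. We denote the incoming and outgoing values at $Q_0$ by
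\[
U_\pm^{\rm in}=U_\pm(Q_0\mp0,\cdot),\qquad U_\pm^{\rm out}=U_\pm(Q_0\pm0,\cdot).
\]
They satisfy
\begin{equation}\label{bc}
U_\pm^{\rm out}=U_\pm^{\rm in}=\lim u_\pm(Q_0,\cdot)\ \text{ on }y>0,\qquad U_\pm^{\rm out}=U_\mp^{\rm in}\ \text{ on }y<0 .
\end{equation}
The first relation is the Lipschitz bound across $Q_0$. For the second, take $\operatorname{supp}\psi\subset(-\infty,0)$ and use $I_++I_-=0$ on short intervals with endpoint $Q_0$, where $u_\pm(Q_0,y)=0$. Consequently
\begin{equation}\label{Philim}
\Phi_\eps\to\int_0^\infty(U_+^{\rm in}-U_-^{\rm in})\,e^{-y}\dd y .
\end{equation}
Finally, $\tE/\eps=y+O(\Delta)$ on bounded parts of the cells $0$ and $1$. So \eqref{tail} implies
\begin{equation}\label{bottom}
|U_+^{\rm in}-1|+|U_-^{\rm in}-z|\le Ce^{\theta y}.
\end{equation}

\medskip
\emph{Step 3: the case $0<\Delta<\infty$.} By \eqref{weak}, inside each cell the $U_\pm$ are bounded weak solutions of
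\[
\pm\partial_qU_\pm+\frac\Delta S\,p_0(q)\,(\partial_y^2-\partial_y)U_\pm=0 .
\]
They are therefore given by the heat kernel. By \eqref{ueq} we also have $U_\pm(q+L,y)=zU_\pm(q,y+F)$. Hence
\begin{equation}\label{walk}
U_\pm^{\rm out}(y)=z^{\pm1}\,\E\,U_\pm^{\rm in}(y\pm F+\mathcal G),
\end{equation}
where $\mathcal G$ is normal with mean $-\Delta$ and variance $2\Delta$.

We solve \eqref{bc} and \eqref{walk} by the Wiener--Hopf method, as in \cite{Mel91}. Define
\[
a_\pm(\xi)=\int_0^\infty U_\pm^{\rm in}e^{-\xi y}\dd y,\qquad
b_\pm(\xi)=\int_{-\infty}^0\big(U_\pm^{\rm in}-U_\pm^{\rm in}(-\infty)\big)e^{-\xi y}\dd y-\frac{U_\pm^{\rm in}(-\infty)}\xi ,
\]
and $a=a_+-a_-$, $b=b_+-b_-$. The function $a$ is analytic for $\re\xi>0$. By \eqref{bottom}, $b-(z-1)/\xi$ is analytic for $\re\xi<\theta$.

Subtract from $U_\pm^{\rm in}$ and $U^{\rm out}_\pm$ their values at $-\infty$. On the strip $0<\re\xi<\min\{\theta,\eta\}$, the resulting functions have the two-sided Laplace transforms $a_\pm+b_\pm$ and $a_\pm+b_\mp$. Thus \eqref{walk} reads $a_\pm+b_\mp=g_\pm(a_\pm+b_\pm)$, that is,
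\[
a_\pm+b_\pm=\pm\frac{b}{1-g_\pm}.
\]
Subtracting these two equations gives $a=\cK b$.

Following \cite{Spi56}, write $\cK=\cK_{\rm l}\cK_{\rm r}$ with
\[
\cK_{\rm l}=\exp\int_{x>0}e^{\xi x}\mathfrak n(\mathrm dx),\qquad \cK_{\rm r}=\exp\int_{x<0}e^{\xi x}\mathfrak n(\mathrm dx).
\]
Fix a vertical line in the strip. To its left, $\cK_{\rm l}^{\pm1}$ is analytic and bounded, and to its right the same holds for $\cK_{\rm r}^{\pm1}$. The identity $a/\cK_{\rm r}=\cK_{\rm l}b$ therefore defines a meromorphic function on $\mathbb C$. Its only singular part is $(z-1)\cK_{\rm l}(0)/\xi$. It is bounded at infinity and tends to zero as $\xi\to+\infty$. By Liouville's theorem it equals $(z-1)\cK_{\rm l}(0)/\xi$. Using \eqref{Philim} and \eqref{logM}, we conclude that
\[
\Phi_\eps\to a(1)=(z-1)\,\cK_{\rm l}(0)\,\cK_{\rm r}(1)=(z-1)M(z).
\]

\medskip
\emph{Step 4: the case $\Delta\to0$.} Now $U_\pm$ does not depend on $q$ in cell $0$, and $U_+=U_-$ for $y<0$. Take $[q_1,q_2]=[Q_{-1},Q_0]$ and write $\tilde\psi=\psi e^{-y}$. By \eqref{ueq}, the boundary term in \eqref{I} equals
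\begin{equation}\label{bterm}
\pm\int_0^\infty u_\pm(Q_0,y)\big(\tilde\psi(y)-z^{-1}\tilde\psi(y+F)\big)\dd y .
\end{equation}
Dividing \eqref{weak} by $\Delta$, we obtain in the limit
\begin{equation}\label{graph}
\sum_\pm\Big(\pm\int_0^\infty U_\pm\,(s\tilde\psi-f\tilde\psi')\dd y+\int_\R U_\pm\,(e^{-y}\psi')'\dd y\Big)=0 .
\end{equation}
Each summand vanishes separately if $\operatorname{supp}\psi\subset(0,\infty)$.

We next show that $U_\pm$ is continuous at $0$. The function $|u|^2$ is periodic and satisfies $\cL|u|^2=2\gamma\eps|\partial_pu|^2$ outside $A$. Test this equation in the same way, with $\psi\ge0$. The terms corresponding to \eqref{I} are $O(\Delta)$, by \eqref{bterm} with $z=1$. We get
\[
\sum_\pm\iint|p|\,|\partial_yu_\pm|^2\,\psi e^{-y}\dd y\dd q\le C ,
\]
where the integral runs over the part of cell $0$ with $|p|>0$. Restricting to $q$ near $P_0$ gives $U_\pm\in H^1_{\rm loc}(\R)$. In particular $U_+(0)=U_-(0)=:U_0$.

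By \eqref{graph}, $U_\pm''=U_\pm'$ for $y<0$ and $U_\pm''-(1\mp f)U_\pm'\pm sU_\pm=0$ for $y>0$. Boundedness and \eqref{bottom} force
\[
U_\pm=1+(U_0-1)e^y\quad(y<0),\qquad U_\pm=U_0e^{\xi_\pm y}\quad(y>0).
\]
The coefficient of $\psi(0)$ in \eqref{graph} gives $U_0(\xi_++\xi_-)=2(U_0-1)$, because the two terms containing $f$ cancel. We now use $\xi_\pm\xi_\pm'=\pm s$ and $\xi_+'+\xi_-'=2-\xi_+-\xi_-$ in \eqref{Philim}:
\[
\Phi_\eps\to\frac{2}{2-\xi_+-\xi_-}\Big(\frac1{1-\xi_+}-\frac1{1-\xi_-}\Big)=\frac{2s}{(1-\xi_+)(1-\xi_-)\,\xi_+'\xi_-'} .
\]
By \eqref{Msmall}, this is also the limit of $(z-1)M(z)$.
\end{proof}

We record the consequences for the jumps. Let
\[
\bar r=\Gamma_0\bD/\gamma .
\]
Since $c\le\bD/\gamma\le C/\eps$, we have $e^{-C/\eps}\le\bar r\le e^{-c/\eps}$, however small $\gamma$ is. Proposition \ref{P:flux} and Theorem \ref{T:flux} give $\Prob_\pi(J\neq0)\le C\bar r$ and, locally uniformly in $s$,
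\begin{equation}\label{onestep}
\E_\pi(z^J-1)=\Omega(z)/\gamma+o(\bar r).
\end{equation}
If we hold $\Delta$ and $F$ fixed, then $r_n/\Gamma$ is the limit of $\gamma\Prob_\pi(J=n)/\Gamma$. Hence $r_n\ge0$.

Let $\breve V$ and $\breve D$ be the right sides of \eqref{mainV} and \eqref{mainD} without the factors $1+o(1)$. Apply $z\partial_z=\bD^{-1}\partial_s$ to \eqref{flux} once and twice at $z=1$. Using $\Phi_\eps(1)=0$, $1-e^{-F}\le\bD$ and $c\le\bD M(1)\le C$, we find
\begin{equation}\label{moments}
\gamma L\,\E_\pi J=(1+o(1))\breve V,\qquad \gamma L^2\,\E_\pi J^2=(1+o(1))\,2\breve D,\qquad c\bar r\le\bD^2\,\E_\pi J^2\le C\bar r .
\end{equation}
The Cauchy--Schwarz inequality then gives $\bD\,\E_\pi|J|\le C\bar r$.

\subsection{Passage to the limit $\eps\to0$}\label{s:limit}

Start the process in $A_0$, and let $0=T_0<T_1<\dots$ be the successive capture times. Let $J_n$ be the change of the well index in step $n$, and let $\bar X_n\in A_0$ be $X_{T_n}$ reduced modulo $L$. We denote by $K$ the transition operator of the chain $\bar X_n$.

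The measure $\mu$ is invariant for the process observed at the rings of the clock. Its restriction to $A$ is therefore subinvariant for $X_{T_n}$. Since $\mu(A_j)=e^{jF}\mu(A_0)$, this means that
\begin{equation}\label{subinv}
\E_\pi\big[e^{-F(J_1+\dots+J_n)}\varphi(\bar X_n)\big]\le\pi(\varphi)\qquad\text{for }\varphi\ge0 .
\end{equation}

We use the following hypocoercivity estimate \cite{DMS15,CLW23}. Suppose that $W$ is replaced in \eqref{SDE} by a smooth potential $\hat W$ with $c\le\hat W''\le C$. Then the semigroup $\hat P_t$ and the Gibbs probability measure $\hat\pi$ satisfy
\begin{equation}\label{hypo}
\|\hat P_t\varphi-\hat\pi(\varphi)\|_{L^2(\hat\pi)}\le C'e^{-c'\gamma t}\|\varphi\|_{L^2(\hat\pi)},\qquad 0<\gamma\le\gamma_0,
\end{equation}
where $c'$ and $C'$ depend only on $c$, $C$ and $\gamma_0$. The constants do not depend on $\eps$, since rescaling $(q,p)$ by $\sqrt\eps$ preserves the bounds on $\hat W''$.

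For a complex measure $\nu$ on $A_0$, let $\|\nu\|_1$ be its total variation. Let $\|\nu\|_*$ be the norm of $\mathrm d\nu/\mathrm d\pi$ in the dual of $L^k(\pi)$, where $k\ge2$ is a large constant.

\begin{lemma}[loss of memory]\label{L:mix}\leavevmode
\begin{enumerate}
\item If $\Xi$ is a functional of the first $n$ steps, then the operator $K_\Xi\varphi(x)=\E_x[\Xi\,\varphi(\bar X_n)]$ has norm at most $C_n\sup_{x\in A_0}(\E_x|\Xi|^4)^{1/4}$ on $L^k(\pi)$.
\item The powers of $K$ are uniformly bounded on $L^k(\pi)$. There is an invariant probability measure $\pi_*$ with $\|\pi_*\|_*\le C$, and
\begin{equation}\label{mix}
\|\nu K^n-\nu(1)\pi_*\|_1\le\min\big\{2\|\nu\|_1,\;Ce^{-cn}\|\nu\|_*\big\}.
\end{equation}
\item For all $n$ we have $\|\pi K^n-\pi\|_1+\|\pi_*-\pi\|_1\le C\eps^{-1}\bar r\min\{1,F/\bD\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $J^{(n)}=J_1+\dots+J_n$. H\"older's inequality gives
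\[
|K_\Xi\varphi(x)|^k\le\E_x\big[e^{-FJ^{(n)}}|\varphi(\bar X_n)|^k\big]\Big(\E_x\big[|\Xi|^{k/(k-1)}e^{FJ^{(n)}/(k-1)}\big]\Big)^{k-1}.
\]
Since $F\le\Delta$, \eqref{rare} gives $\E_xe^{2F|J|/(k-1)}\le2$ for large $k$. Apply the Cauchy--Schwarz inequality to the second factor, and integrate the first one using \eqref{subinv}.

(2) Choose $\hat W$ equal to $W$ on $\Sigma$. Let $\hat K$ be the transition operator of the modified process between two rings. By \eqref{hypo} and interpolation with $L^\infty$, the norm of $\hat K^n-\hat\pi$ on $L^k(\hat\pi)$ is at most $Ce^{-cn}$. Fix $n=n_0$ such that this is at most $1/4$. Note that $\pi=\hat\pi(\,\cdot\mid A_0)$ and $\hat\pi(A_0)\to1$.

Drive both processes by the same noise and the same clock. The two chains agree for $n_0$ steps, unless the path leaves $\Sigma$ or is outside $A_0$ at one of the first $n_0$ rings. By \eqref{rare} and \eqref{time}, this exceptional event has probability $O(\eps)$, uniformly in $x\in A_0$. Its contribution to $K^{n_0}$ has norm $o(1)$ by (1). Its contribution to $\ind_{A_0}\hat K^{n_0}\ind_{A_0}$ has norm $o(1)$ by H\"older's inequality and the invariance of $\hat\pi$. Hence $K^{n_0}-\pi$ has norm at most $1/2$ on $L^k(\pi)$.

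By duality, $\|\nu K^n\|_*\le Ce^{-cn}\|\nu\|_*$ whenever $\nu(1)=0$. This proves (2), with $\pi_*=\lim\pi K^n$.

(3) Let $\nu=\pi K-\pi$, so that $\pi K^n-\pi=\sum_{i<n}\nu K^i$. By \eqref{subinv}, the part of $\pi K$ with $J=0$ is at most $\pi$. Hence $\|\nu\|_1\le2\Prob_\pi(J\ne0)\le C\bar r$, and also $\|\nu\|_*\le C$.

Suppose now that $F/\bD$ is below a small constant. Then \eqref{flux} at $z=e^{-F}$ shows that $\E_\pi e^{-FJ}=1$, so \eqref{subinv} is an equality for $n=1$. Thus $\nu=\pi K_\Xi$ with $\Xi=1-e^{-FJ}$. It follows that $\|\nu\|_1\le2\E_\pi\Xi_+\le2F\,\E_\pi|J|\le C\bar rF/\bD$, and (1) with \eqref{rare} gives $\|\nu\|_*\le CF/\bD$.

In both cases the claim follows from \eqref{mix} and
\begin{equation}\label{sum}
\sum_{n\ge0}\min\{\bar r,e^{-cn}\}\le C\bar r/\eps .\qedhere
\end{equation}
\end{proof}

\begin{theorem}[limit dynamics]\label{T:dyn}
The first statement of the main result holds.
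\end{theorem}

\begin{proof}
\emph{The chain.} We first start from $\pi$. Lemma \ref{L:mix}(3) and \eqref{rare} give $\Prob_\pi(J_n\ne0)\le C\bar r$ for all $n$. For $|z|=1$ let $K_z\varphi(x)=\E_x[z^J\varphi(\bar X_1)]$ and $\nu_n=\pi K_z^n$. Then $\nu_n(1)=\E_\pi z^{J^{(n)}}$, $|\nu_n|\le\pi K^n$, and
\[
\nu_n=\pi K^n+\sum_{i<n}\nu_i(K_z-K)K^{n-1-i}.
\]
We have $\|\nu_i(K_z-K)\|_1\le C\bar r$ and $\|\nu_i(K_z-K)\|_*\le C$. Lemma \ref{L:mix} and \eqref{sum} therefore yield $\|\nu_n-\nu_n(1)\pi\|_1\le C\bar r/\eps$. Since $|(K_z-K)1|\le2e^{-c/\eps}$, it follows that
\begin{equation}\label{recursion}
\nu_{n+1}(1)=\nu_n(1)\,\E_\pi z^J+o(\bar r)
\end{equation}
uniformly in $n$. Together with \eqref{onestep}, this gives for $n\le C/\bar r$ and fixed imaginary $s$
\begin{equation}\label{char}
\E z^{J^{(n)}}=\exp\big(n\Omega(z)/\gamma\big)+o(1).
\end{equation}
The initial data in the main result satisfy $\|\varrho(0)\|_*\le e^{C/\eps}$. After $\lceil\eps^{-2}\rceil$ steps, the law of the chain is within $o(1)$ of $\pi$, and the probability of an earlier jump is $o(1)$. So \eqref{char} holds for these data as well. For the same reason, a given set of $o(1/\bar r)$ steps contains a jump with probability $o(1)$.

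\emph{Real time.} By \eqref{time}, the increments of $\gamma T_n$ have conditional mean $1+O(\eps)$ and conditional second moment $O(\eps^{-2})$. By Doob's inequality, $\max_{n\le C/\bar r}|\gamma T_n-n|=o(1/\bar r)$ in probability. For $t\le t_*/(\Gamma\bD)$, the well of the last capture before $t$ is hence $J^{(\lfloor\gamma t\rfloor)}$ with probability $1-o(1)$.

If $X_t$ is not in the cell of this capture, then the step containing $t$ leaves the corresponding translate of $\Sigma$. The $T_n$ with $n\ge1$ are rings of a clock of rate $\gamma$. By \eqref{rare} and \eqref{time}, this event has probability at most
\[
\E\sum_{n:\,T_n\le t}\min\big\{e^{-c/\eps},\,e^{C/\eps-c\gamma(t-T_n)}\big\}\le C\eps^{-1}e^{-c/\eps}.
\]
We conclude that $\sum_jz^jm_j(t)=e^{t\Omega(z)}+o(1)=\sum_jz^j\breve m_j(t)+o(1)$.

Along subsequences of parameters and times, $t\,\Omega(e^{s\bD})$ converges to a continuous function of $s$, by Lemma \ref{L:M}. By L\'evy's continuity theorem, the laws of $\bD j$ under $m(t)$ and $\breve m(t)$ then have the same weak limit. This proves \eqref{main1}. If $\bD$ stays bounded away from zero, weak convergence on the lattice implies convergence in $\ell^1$.
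\end{proof}

\begin{theorem}[effective velocity and diffusion]
The formulas \eqref{mainV} and \eqref{mainD} hold.
\end{theorem}

\begin{proof}
Start the chain from $\pi_*$ and write $\E_*$ for the expectation. The ergodic theorem gives $V=L\,\E_*J/\E_*T$, and $\gamma\E_*T=1+O(\eps)$. By \eqref{rare} and Lemma \ref{L:mix}(3),
\begin{equation}\label{compare}
\bD\,|\E_*J-\E_\pi J|+\bD\,\big|\E_*|J|-\E_\pi|J|\big|+\bD^2\,|\E_*J^2-\E_\pi J^2|\le e^{-c/\eps}\,\bar r\min\{1,F/\bD\}.
\end{equation}
By \eqref{moments} and Lemma \ref{L:M}, $\bD\,\E_\pi J\ge c\bar r\min\{1,F/\bD\}$. Hence \eqref{moments} and \eqref{compare} prove \eqref{mainV}.

The variables $\Xi_n=\bD\big(LJ_n-V(T_n-T_{n-1})\big)$ are stationary and centered, and their partial sums equal $\bD(q_{T_n}-VT_n)+O(1)$. The function $h(x)=\E_x\Xi_1$ is bounded. By \eqref{mix}, $K^nh$ decays geometrically in $L^1(\pi_*)$, and hence in $L^2(\pi_*)$. So the Poisson equation for $h$ has a solution in $L^2(\pi_*)$, and the partial sums satisfy a central limit theorem by martingale approximation \cite{GL78}. Comparing with the central limit theorem for $q_t$ gives
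\[
2D\,\bD^2\,\E_*T=\E_*\Xi_1^2+2\sum_{n\ge0}\nu K^nh,\qquad \nu=\pi_*K_{\Xi_1}.
\]
We have $\bD V\le C\gamma\bar r$, and $\E_x(\gamma T)^4\le C\eps^{-4}$ by \eqref{time}. Together with \eqref{rare}, \eqref{compare} and Lemma \ref{L:mix}(1), this yields
\[
\E_*\Xi_1^2=\bD^2L^2\,\E_\pi J^2+o(\bar r),\qquad \|\nu\|_1\le C\bar r,\qquad \|\nu\|_*\le C,\qquad \sup|h|\le e^{-c/\eps}.
\]
Since $\nu(1)=0$, the series is $o(\bar r)$ by \eqref{mix} and \eqref{sum}. Now \eqref{moments} gives \eqref{mainD}.
\end{proof}

\appendix
\section{Kramers' turnover in a double-well potential}\label{s:dw}

In this appendix $W$ is a fixed smooth potential with exactly three critical points $P_-<Q<P_+$, all nondegenerate. We assume that $W''$ is bounded, and that $W''\ge c>0$ outside a compact set. The wells may have different depths.

Let $S_\pm=2\int\sqrt{2(W(Q)-W)}\dd q$, integrated over the component of $\{W<W(Q)\}$ that contains $P_\pm$, and let $\Delta_\pm=\gamma S_\pm/\eps$. Define $\Gamma_0$ and $\Gamma$ by \eqref{Gamma}, with $P_-$ and $Q$ in place of $P_0$ and $Q_0$. The depopulation factor of \cite{MM86} is
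\[
\Upsilon(\Delta)=\exp\Big(\frac1\pi\int_0^\infty\frac{\log\big(1-e^{-\Delta(x^2+1/4)}\big)}{x^2+1/4}\dd x\Big)=\exp\Big(-\sum_{n\ge1}\frac{\alpha(n\Delta,0)}n\Big).
\]
The two expressions agree by the computation in \eqref{logM}, taken on the line $\re\xi=1/2$. The proof of Lemma \ref{L:M} gives $\Upsilon(\Delta)\to1$ as $\Delta\to\infty$, and $\Upsilon(\Delta)\sim\Delta$ as $\Delta\to0$.

\begin{theorem}[Mel'nikov--Meshkov formula]
Suppose that $\varrho(0)\le e^{1/\eps}$ is supported in a sufficiently small fixed ball around $(P_-,0)$. Let $\tau$ be the hitting time of a sufficiently small fixed ball around $(P_+,0)$, and put
\[
r=\Gamma\,\frac{\Upsilon(\Delta_-)\,\Upsilon(\Delta_+)}{\Upsilon(\Delta_-+\Delta_+)} .
\]
Then $\sup_{t\ge0}|\Prob(\tau>t)-e^{-rt}|\to0$ as $\eps\to0$, uniformly in $0<\gamma\le\gamma_0$.
\end{theorem}

\begin{proof}
\emph{A priori bounds.} For small $a$, the function $\tE=E-W(Q)+a\gamma pW'$ is coercive and satisfies the differential inequalities of Lemma \ref{L:energy}. Let $A_\pm$ be small sublevel sets of $\tE$ around $(P_\pm,0)$, with $A_+$ inside the target ball. Lemma \ref{L:lyap} holds with the same proof.

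Put $J=1$ for capture in $A_+$ and $J=0$ for capture in $A_-$. Then \eqref{rare} and \eqref{time} hold for $x\in A_-$. The only change is in the second bound of \eqref{time}, where we apply Dynkin's formula up to the first visit to $q=Q$. Such a visit has probability at most $e^{-c/\eps}$, and the remaining time is controlled by the first bound of \eqref{time} and the Cauchy--Schwarz inequality.

Let $u(x)=\Prob_x(J=1)$ and $\pi=\mu(\,\cdot\mid A_-)$. Integrating $\cL u$ over $q<Q$ gives
\[
r_\eps:=\gamma\,\Prob_\pi(J=1)=\Gamma_\eps\Phi_\eps .
\]
We show that $r_\eps/r\to1$ along sequences for which $\gamma/\eps$ converges in $[0,\infty]$.

\emph{The case $\gamma/\eps\to\infty$.} Step 1 in the proof of Theorem \ref{T:flux} gives $\Phi_\eps=\lambda/\omega_Q+o(1)$.

\emph{Finite positive limit.} Step 2 applies with $p_0=\sqrt{2(W(Q)-W)_+}$ and with $\gamma/\eps$ in place of $\Delta/S$. The limits in \eqref{bottom} are now $0$ and $1$. The identity $I_++I_-=0$, used on short intervals around the two outer turning points, gives $U_+=U_-$ at these points. Composing the heat kernels for the outward and the return trip, we find
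\[
a_\pm+b_\mp=g_\pm\,(a_\mp+b_\mp),\qquad g_\pm=e^{\Delta_\pm\xi(\xi-1)} .
\]
Equivalently, $a_\pm+b_\pm=\pm a/(1-g_\mp)$. Hence $b=\cK a$, with $\cK$ built from these $g_\pm$ as in \eqref{symbol}. The singular part of $b$ is $1/\xi$. The Liouville argument of Step 3, applied to $\cK_{\rm r}a=b/\cK_{\rm l}$, gives
\[
\Phi_\eps\to a(1)=\frac1{\cK_{\rm l}(0)\,\cK_{\rm r}(1)}=\frac{\Upsilon(\Delta_-)\,\Upsilon(\Delta_+)}{\Upsilon(\Delta_-+\Delta_+)} .
\]

\emph{The case $\gamma/\eps\to0$.} In the well around $P_\pm$, the weak limit is a function $U^\pm(y)$ that depends neither on $q$ nor on the sign of $p$. Moreover $U^+=U^-$ for $y>0$. Taking $[q_1,q_2]$ to contain both wells in \eqref{weak} gives
\[
\sum_\pm S_\pm\int U^\pm(e^{-y}\psi')'\dd y=0 .
\]
Each term vanishes separately if $\operatorname{supp}\psi\subset(-\infty,0)$, as one sees by splitting the interval at $Q$. The estimate for $|u|^2$ in Step 4 shows that both functions are continuous. They therefore equal a constant $U_0$ for $y>0$, while for $y<0$
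\[
U^-=U_0e^y,\qquad U^+=1-(1-U_0)e^y,\qquad\text{with}\quad S_-U_0=S_+(1-U_0).
\]
The identity \eqref{flux2} for the left well now gives
\[
r_\eps=(1+o(1))\,\Gamma_0\Delta_-U_0=(1+o(1))\,\Gamma_0\,\frac{\Delta_-\Delta_+}{\Delta_-+\Delta_+}=(1+o(1))\,r .
\]

\emph{Exponential law.} Consider the chain of captures in $A_-$, restarted from $\pi$ whenever $J=1$. The part of $\pi K$ with $J=0$ is at most $\pi$. Hence $\pi K\le2\pi$ and $\|\pi K-\pi\|_1\le2\bar r$, where now $\bar r=r_\eps/\gamma$.

Using $\pi K^n\le2^n\pi$ in place of \eqref{subinv}, the proof of Lemma \ref{L:mix} gives (1), (2), and (3) with the bound $C\bar r/\eps$. Since $J\ge0$, the proof of \eqref{recursion} applies with $z=0$. It shows that the number of steps up to the first capture in $A_+$, multiplied by $\bar r$, is asymptotically standard exponential. The treatment of the initial data and the time change in the proof of Theorem \ref{T:dyn} turn this into the claimed law for the time of that capture.

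Finally, $\tau$ is at most this time, and $\tE\le-c$ on the target ball. By \eqref{superm}, with probability $1-o(1)$ the process is captured in $A_+$ within time $\eps^{-2}/\gamma=o(1/r)$ after $\tau$.
\end{proof}

\end{document}
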